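\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Open Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sF}{\mathsf F}
\newcommand{\sM}{\mathsf M}
\newcommand{\dm}{\,d\mathfrak m}
\DeclareMathOperator{\dv}{div}
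\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Global compressible flows with vorticity]{Global smooth compressible Euler flows with vorticity from bounded data without vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the full compressible Euler equations for a polytropic gas in $\R^d$, for any $d\ge2$ and any $\gamma>1$. We construct an open set of Cauchy data, with bounded velocity and with density and sound speed between two positive constants, whose solutions stay smooth for all positive time. The data need no symmetry. Their vorticity and entropy may be of any size, provided that the gas also carries a sufficiently fast bounded outflow obeying an expansion condition. Rarefaction then occurs along every sound ray. If $\gamma<\frac{d+1}{d-1}$, a range which contains all ideal gases in $3$-D, the solutions are not perturbations of a pressureless flow: at all large times they carry a compression wave of critical strength, which never breaks.
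\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A compressible fluid carries two kinds of disturbances. Sound travels along the acoustical cones, while vorticity and entropy travel with the particles. Sound waves tend to steepen into shocks. Vorticity and entropy do not disperse, and they act as a lasting source of sound. A flow can remain smooth for all time only if both kinds are kept under control.

For isentropic flow in one dimension, the absence of initial compression is necessary and sufficient for global smoothness, see Lax \cite{Lax} and Chen-Pan-Zhu \cite{CPZ}. In several dimensions most results concern breakdown. After the blow-up theorem of Sideris \cite{Sideris}, the formation of shocks was described by Christodoulou \cite{Chr} and Christodoulou-Miao \cite{CM} for irrotational flow, and by Luk-Speck \cite{LS1,LS2} and Buckmaster-Shkoller-Vicol \cite{BSV} in the presence of vorticity. Implosions were found by Merle-Rapha\"el-Rodnianski-Szeftel \cite{MRRS}, and blow-up of vorticity by Chen-Cialdea-Shkoller-Vicol \cite{CCSV}. Recently Klainerman-Wang-Yang-Yu \cite{KWYY} showed that sufficiently small, nontrivial, compactly supported irrotational perturbations of a non-vacuum constant state in $3$-D always form shocks.

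The known global results fall into two groups. The first allows vorticity, but relies on a vacuum. Serre \cite{Serre} and Grassin \cite{Grassin} treated a small density decaying at infinity, and a velocity whose gradient is bounded and has its spectrum uniformly away from $(-\infty,0]$. Such a velocity is unbounded. See Ghoshal-Jana \cite{GJ} for a variant, again with small density. For a finite mass of gas expanding into vacuum, one can refer to Had\v zi\'c-Jang \cite{HJ}, Shkoller-Sideris \cite{SS}, Parmeshwar-Had\v zi\'c-Jang \cite{PHJ} and Rickard-Had\v zi\'c-Jang \cite{RHJ}.

The second group deals with bounded data, but excludes vorticity. Wang \cite{Wang} discovered that an expansion condition on irrotational isentropic data in an annulus yields a global solution in the exterior region, with neither symmetry nor smallness of the transversal derivatives. Yu \cite{Yu} built irrotational global solutions by solving backward from infinity. Abbrescia-Speck-Yu \cite{ASY} proved global existence for small spherically symmetric data with a signed $1/r$ tail. Chen, El-Katri, Hu and Shen \cite{CEHS} obtained large radial supersonic solutions when both wave families are rarefactive; if the origin is included, the density vanishes there. For perturbations of these radial flows of size $\epsilon$ with vorticity and entropy, El-Katri \cite{EK} proved existence up to a time which is a power of $\log(1/\epsilon)$.

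Special solutions such as shear flows are of course global, but this says nothing about the data near them. To the best of our knowledge, the following question has remained open.

\begin{problem}\label{prob}
For a polytropic gas in dimension $d\ge2$, is there an open set of bounded Cauchy data, uniformly away from vacuum and with no constraint on symmetry, vorticity or entropy, whose solutions are smooth for all $t\ge0$?
\end{problem}

We answer it affirmatively for every $d\ge 2$ and every $\gamma>1$. The guiding idea comes from \cite{Wang}. There, a large transversal derivative is governed by a Riccati equation whose quadratic term is made favorable by a sign condition. Its product with the lapse of the characteristic foliation is almost conserved, as in \cite{Chr}, so that the lapse grows. Only the scaling and angular derivatives are treated as perturbations. We carry this scheme over from the sound cones to the material spheres, which are characteristic for vorticity and entropy. The growth of their lapse then suppresses both kinds of disturbances.

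\subsection{The equations and the main theorem}

The density $\rho>0$, velocity $v$ and entropy $S$ satisfy, on $[0,\infty)\times\R^d$,
\begin{equation}\label{euler}
\begin{cases}
\p_t\rho+\dv(\rho v)=0,\\
\rho(\p_t+v\cdot\nabla)v+\nabla p=0,\\
(\p_t+v\cdot\nabla)S=0,
\end{cases}
\qquad p=\gamma^{-1}\rho^\gamma e^S,\quad\gamma>1.
\end{equation}
The sound speed is $c_s=(\rho^{\gamma-1}e^S)^{1/2}$, and $\curl v$ denotes the antisymmetric part of $\nabla v$. A \emph{sound ray} is a solution, with $\xi\ne0$, of
\begin{equation}\label{ray}
\dot x=v+c_s\frac{\xi}{|\xi|},\qquad \dot\xi=-\nabla(v\cdot\xi)-|\xi|\nabla c_s .
\end{equation}
The gradient of an optical function is transported as $\xi$ is, so $|\xi|$ measures the density of the wave fronts. Rarefaction means $|\xi|\to0$. We fix throughout
\[
n=d-1,\qquad\alpha=\frac{\gamma-1}2,\qquad b=\frac12\min(n\alpha,1).
\]

With $\langle x\rangle=(1+|x|^2)^{1/2}$, our outflow is a multiple of
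\[
U(x)=V(\log\langle x\rangle)\frac{x}{\langle x\rangle}.
\]

\begin{assumption}\label{ass}
The profile $V$ is real on $[0,\infty)$ and holomorphic in the sector $\Gamma=\{y\in\mathbb C:|\arg(2+y)|<\vartheta,\ |2+y|>1\}$ for some $0<\vartheta<1$. It satisfies
\begin{equation}\label{A1}\tag{\bf A1}
|V(y)|+|2+y|^2|V'(y)|\le A_0\quad\text{in }\Gamma
\end{equation}
and the expansion condition
\begin{equation}\label{A2}\tag{\bf A2}
q_0:=\min\Big\{V(0),\ \inf_{y\ge0}(2+y)^2V'(y)\Big\}>0 .
\end{equation}
\end{assumption}

An example is $V(y)=\frac{1+y}{2+y}$, for which $|U|<1$. For an integer $N>\frac d2+1$ and a number $\delta>0$, we measure the perturbations by
\[
\|f\|_{H^N_\delta}^2=\sum_{|\beta|\le N}\int_{\R^d}\langle x\rangle^{2|\beta|+2\delta-d}|\p^\beta f|^2\,dx .
\]
The space $H^N_\delta$ contains all compactly supported $H^N$ functions, and its elements are $O(\langle x\rangle^{-\delta})$. A constant is called \emph{universal} if it depends only on $d,\gamma,N,\delta,\vartheta,A_0,q_0$. The symbols $\les$, $\ges$, $\approx$ and $C$ refer to universal constants.

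\begin{theorem}[Main theorem]\label{main}
Let $d\ge2$, $\gamma>1$, and let $V$ satisfy Assumption \ref{ass}. There is a universal constant $M_0$ with the following property. Let $M\ge M_0$ and consider the data
\begin{equation}\label{data}
(\rho,v,S)|_{t=0}=(e^{\varrho_0},\,MU+v_0,\,S_0),
\end{equation}
where
\begin{equation}\label{A3}\tag{\bf A3}
\|(\varrho_0,v_0,S_0)\|_{H^N_\delta}\le A_0 .
\end{equation}
\begin{enumerate}
\item The problem \eqref{euler}, \eqref{data} has a unique $C^1$ solution with $\rho>0$ on $[0,\infty)\times\R^d$. It belongs to $C([0,\infty);H^N_{\rm loc})$ and is $C^\infty$ if the data are. Moreover $\rho+|S|\les1$, $|v|\les M$, and
\[
|\nabla v|+|\nabla c_s|\les\frac{M}{1+Mt},\qquad|\curl v|\les\frac1{1+Mt}.
\]
\item Along each particle path and each sound ray,
\[
|t\nabla v-I|+t|\nabla c_s|=O(t^{-b})\quad\text{as }t\to\infty,
\]
with a constant depending on the curve. The quantity $t^d\rho$ has a positive limit along each particle path, and $t|\xi|$ has a positive limit along each sound ray.
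\item If $\gamma<\frac{d+1}{d-1}$, there is $\mu_0=\mu_0(d,\gamma)>0$ such that, for every sufficiently large $t$, on some sphere $\{|x|=r(t)\}$ we have
\[
t\,\p_r\frac{2c_s}{\gamma-1}\ge\mu_0,\qquad t\,\p_r\Big(v_r-\frac{2c_s}{\gamma-1}\Big)\le-\mu_0 .
\]
Here $v_r$ is the radial component of $v$.
\end{enumerate}
\end{theorem}

\begin{remark}
The data fill a ball of $H^N_\delta$, so part (1) settles Open Problem \ref{prob}. The radius $A_0$ is arbitrary. Thus any smooth compactly supported perturbation of the state of rest with positive density, whichever singularity it would form, yields a global smooth solution once a large multiple of the fixed bounded field $U$ is added to its velocity.
\end{remark}

\begin{remark}
The constant $\mu_0$ does not depend on $M$. Hence, in the range of part (3), the gradient of the sound speed has the same order $1/t$ as that of the velocity, however fast the outflow is. In addition, the incoming Riemann invariant is compressed at this rate. The flow is therefore neither close to a pressureless one, as in \cite{Serre,Grassin}, nor rarefactive in both families, as in \cite{CEHS}.
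\end{remark}

\begin{remark}
The initial density and entropy tend to constants at infinity, but the velocity tends to a radial outflow with large Mach number. We make no claim about data which tend to a state of rest, and in particular none about the problem proposed in \cite{Wang}.
\end{remark}

\subsection{Motivation}
This subsection and the next are heuristic and are not used in the proof. We rescale so that the velocity is close to $U$ and the sound speed is of size $\ve=M^{-1}$.

Without pressure, the particle starting at $a$ would be at $a+tU(a)$. Put $\ell=\langle a\rangle$, $y=\log\ell$ and $T=t/\ell$. This motion stretches the angular directions by $R=1+VT$ and the radial direction by $h=1+\kappa T$, where $\kappa\approx V'(y)$. The factor $h$ is the lapse of the foliation by material spheres. The sound speed is $c=\ve(R^nh)^{-\alpha}$, and the importance of the pressure is measured by $\mu=Tc/h$. At $T=\kappa^{-1}$ we find
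\[
\mu\approx\ve\,\kappa^{\,n\alpha-1}.
\]
A bounded velocity forces $\int\kappa\,dy<\infty$. If $n\alpha<1$, that is $\gamma<\frac{d+1}{d-1}$, the pressure therefore reaches full strength on distant spheres, for every $\ve>0$. This is the basic obstacle to extending \cite{Serre,Grassin} to bounded data.

\subsection{A model system}
For large $\ell$ and $T$, the radial equations of Section \ref{setup} reduce to
\[
\p_Th=\frac{k+n\mu c}{1-\mu^2},
\]
where $k$ is the scaling derivative of the radial velocity. It turns out that $k$ stays close to its initial value $\kappa$. If we freeze it, then $Y=Tk/h$ and $\mu$ solve the Riccati system
\[
T\p_TY=Y\Big(1-\frac{Y+n\mu^2}{1-\mu^2}\Big),\qquad
T\p_T\mu=\mu\Big(1-n\alpha-(1+\alpha)\frac{Y+n\mu^2}{1-\mu^2}\Big).
\]
Let $n\alpha<1$. For $\kappa=0$ the orbit ends at the saddle $Y=0$, $\mu^2=(1-n\alpha)/d$. It represents a self-similar flow around a cavity, of the kind studied in Zhang-Zheng \cite{ZZ}. The condition \eqref{A2} makes $Y$ positive. The orbit then leaves the saddle on the expanding side and tends to $(Y,\mu)=(1,0)$, where all directions expand at the same rate.

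The departure takes place when $T$ is a power of $\kappa^{-1}$, and until then a disturbance can be amplified by such a power. This explains the rate in \eqref{A1} and \eqref{A2}. It is fast enough for $V$ to be bounded, and so slow that the amplification is only a power of $\log\ell$. A slowly decaying tail with a sign also drives the result of \cite{ASY}.

\subsection{Main steps of the proof}
\begin{enumerate}
\item \emph{Control of the lapse.} We write the radial equations as a transport system along particle paths, in which the scaling derivatives of the velocity and sound speed are parameters. By \eqref{A2} the lapse increases, and its equation is dissipative. This gives estimates uniform in $T$.
\item \emph{Control of the scaling derivatives.} We recover the parameters by iteration in a complex neighborhood of $y$, with radius comparable to $2+y$. Each step gains a power of $2+y$, in the manner of analytic averaging theory \cite{Nei}. The outcome is a radial flow solving the equations up to any prescribed negative power of $2+y$.
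\item \emph{Control of the weighted energies.} We estimate the difference between the true solution and the radial flow. The damping produced by the expansion is used as in \cite{Serre,Grassin}. The amplification is absorbed by a weight in the spirit of Alinhac's ghost weight \cite{Ali} and of the logarithmic weights in \cite{Wang}. It works because the cones $T=\mathrm{const}$ are uniformly spacelike.
\end{enumerate}

\subsection{Organization}
Section \ref{setup} derives the transport system. The three steps above are carried out in Sections \ref{lapse}, \ref{approx} and \ref{energy}. Theorem \ref{main} is proved in Section \ref{final}.

\section{Geometric set-up and the transport system}\label{setup}

\subsection{Symmetrization and scaling}
As in \cite{MUK,Grassin}, we use a power of the pressure as an unknown. Set
\[
\sigma=\alpha^{-1}\rho^\alpha e^{\alpha S/\gamma},\qquad K=e^{S/\gamma},\qquad\text{so that}\quad c_s=\alpha\sigma\sqrt K .
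\]
For $\rho>0$, the system \eqref{euler} is equivalent to
\begin{equation}\label{sym}
\begin{cases}
(\p_t+v\cdot\nabla)\sigma+\alpha\sigma\dv v=0,\\
(\p_t+v\cdot\nabla)v+\alpha K\sigma\nabla\sigma=0,\\
(\p_t+v\cdot\nabla)K=0 .
\end{cases}
\end{equation}
It is invariant under $(\sigma,v,K)(t,x)\mapsto(\ve\sigma,\ve v,K)(\ve t,x)$. We make this change with $\ve=M^{-1}$, which is assumed small from now on. Since $H^N_\delta$ is a Banach algebra embedded in $L^\infty$ (see \eqref{moser}), the data become $(\ve\alpha^{-1}+\phi_0,\,U+w_0,\,K_0)$ with
\begin{equation}\label{data2}
\|(\phi_0,w_0)\|_{H^N_\delta}\les\ve,\qquad\|K_0-1\|_{H^N_\delta}\les1,\qquad K_0\approx1 .
\end{equation}

\subsection{Material coordinates}
For a label $a\in\R^d$ and $t\ge0$, we define
\begin{gather*}
\ell=\langle a\rangle,\qquad y=\log\ell,\qquad\La=2+y,\qquad\omega=1-e^{-2y}=\frac{|a|^2}{\ell^2},\\
T=\frac t\ell,\qquad\tau=1+T,\qquad Q=\La^2\tau^{-b},\qquad\theta=\frac Q{1+Q}\approx\min(1,Q).
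\end{gather*}
Note that $t+\ell=\ell\tau$, and that for a function $f(T,y)$,
\begin{equation}\label{chain}
\p_tf=\ell^{-1}f_T,\qquad\p_af=\frac a{\ell^2}(f_y-Tf_T).
\end{equation}

Two smooth functions $R(T,y)$ and $c(T,y)$, with $u=R_T$, determine a radial motion $x=X(t,a)$ and fields $\bar v$, $\bar\sigma$ by
\begin{equation}\label{radial}
X=aR,\qquad\bar v(t,X)=\p_tX=\frac a\ell\,u,\qquad\bar\sigma(t,X)=\alpha^{-1}c .
\end{equation}
By \eqref{chain}, the matrix $\p_aX$ is symmetric. Its eigenvalue on $a^\perp$ is $R$, and its eigenvalue on $a$ is the lapse
\begin{equation}\label{ht}
\tilde h=R+\omega(R_y-Tu).
\end{equation}
The corresponding eigenvalues of $\nabla\bar v$ are $u/(\ell R)$ and $\tilde h_T/(\ell\tilde h)$. Inserting $(\bar\sigma,\bar v,1)$ into the first two equations of \eqref{sym} leaves the residual $\cR=(\cR_0,\cR_1)$, where
\begin{equation}\label{res}
\cR_0=\frac1\ell\Big(\frac{c_T}\alpha+c\,\frac{nu}R+c\,\frac{\tilde h_T}{\tilde h}\Big),\qquad
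\cR_1=\frac a{\ell^2}\Big(u_T+\frac c{\alpha\tilde h}(c_y-Tc_T)\Big).
\end{equation}

\subsection{The transport system}
The scaling derivative $\p_y$ enters the evolution only through
\begin{equation}\label{hat}
\hat k=(1-\omega)u+\omega u_y,\qquad\hat\jmath=\alpha^{-1}c_y .
\end{equation}
We replace these by prescribed functions $k$, $j$, and regard the lapse as a separate unknown $h$. With
\begin{gather}
c=\ve R^{-n\alpha}h^{-\alpha},\qquad\mu=\frac{Tc}h,\qquad\nu=\frac{nTu}R,\label{cmn}\\
\cG=\frac ch\cdot\frac{\nu c+\mu k+j}{1-\omega\mu^2},\qquad
\cH=\frac{k+\omega\mu(\nu c+j)}{1-\omega\mu^2},\label{GH}
\end{gather}
the \emph{transport system} is
\begin{equation}\label{ode}
R_T=u,\quad u_T=-\cG,\quad h_T=\cH,\qquad(R,u,h)|_{T=0}=(1,V,1).
\end{equation}

\begin{lemma}\label{reslem}
Let $(R,u,h)$ solve \eqref{ode}, with $c$ given by \eqref{cmn}. Then $\tilde h=h$ at $T=0$, and
\begin{gather}
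\tilde h_T=\hat k+\omega T\cG=h_T+\hat k-k,\label{hdiff}\\
\cR_0=\frac c\ell\Big(\frac{\tilde h_T}{\tilde h}-\frac{h_T}h\Big),\qquad
\cR_1=\frac a{\ell^2}\Big(\Big(\frac h{\tilde h}-1\Big)\cG+\frac c{\tilde h}(\hat\jmath-j)\Big).\label{res2}
\end{gather}
\end{lemma}

\begin{proof}
The definitions \eqref{GH} give
\[
\cH=k+\omega T\cG,\qquad\cG=\frac ch(\nu c+\mu\cH+j).
\]
Differentiating \eqref{ht} and using the first identity yields \eqref{hdiff}. By \eqref{cmn},
\begin{equation}\label{cT}
-\alpha^{-1}c_T=c\Big(\frac{nu}R+\frac{h_T}h\Big),\qquad-\alpha^{-1}Tc_T=\nu c+\mu\cH .
\end{equation}
Substituting this and the second identity into \eqref{res} gives \eqref{res2}.
\end{proof}

The initial value of $\hat k$ is
\[
\kappa(y)=(1-\omega)V+\omega V'.
\]
For $y\ge0$ this is a convex combination of $V\ge q_0$ and $V'\ge q_0\La^{-2}$. Together with \eqref{A1}, this gives
\begin{equation}\label{kappa}
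V\approx1,\qquad\kappa\approx\La^{-2},\qquad1-\omega\les\kappa\qquad(y\ge0).
\end{equation}

\section{Control of the lapse}\label{lapse}

In this section we fix $y_*\ge0$ and denote by $V_*,\omega_*,\kappa_*,\La_*$ the values at $y_*$. All constants are independent of $y_*$.

\subsection{Frozen parameters}

\begin{lemma}\label{frozen}
The solution of \eqref{ode} with $(V,\omega,k,j)=(V_*,\omega_*,\kappa_*,0)$ exists for all $T\ge0$ and satisfies
\begin{gather}
|u-V_*|\les\ve,\qquad R\approx\tau,\qquad1+\kappa_*T\le h\les\tau,\qquad c\les\ve\tau^{-2b},\label{f1}\\
\omega_*\mu^2\le\frac23,\qquad\frac{\tau c}h\le\frac56,\qquad\frac{\tau c}h\les\ve\La_*^2\tau^{-2b},\label{f2}\\
h_T\approx\kappa_*+\omega_*\mu\nu c\les\kappa_*+c\les\frac h\tau .\label{f3}
\end{gather}
Also $\mu\le\ve T$, $0\le\nu\le n$, and $\nu\ge\frac34$ for $T\ge T_0$, where $T_0$ is universal.
\end{lemma}

\begin{proof}
We work on the maximal interval on which $u>V_*/2$ and $\omega_*\mu^2<\frac23$. There $\cG\ge0$ and $\cH\ge\kappa_*>0$. Hence $u$ is non-increasing and
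\[
1+Tu\le R\le1+TV_*,\qquad h\ge1+\kappa_*T\ges\kappa_*\tau .
\]
It follows that $0\le\nu\le n$, $c\le\ve$, $\mu\le\ve T$, $\kappa_*\mu\le c$ and $c\les\ve\tau^{-2b}$. The last bound in \eqref{f2} follows as well. By \eqref{kappa}, $(1-\omega_*)\mu\les\ve$, so that $\mu^2\le\frac23+C\ve\mu$. Therefore
\[
\frac{\tau c}h=\mu+\frac ch\le\sqrt{2/3}+C\ve\le\frac56 .
\]
This gives \eqref{f3}, and in particular $h_T\les1$. It also gives
\[
0\le\cG\le3d\,\frac{c^2}h\les\ve\tau^{-1-2b}.
\]
Thus $|u-V_*|\les\ve$, which improves the first assumption and implies $\nu\ge\frac34$ for $T\ge T_0$.

Suppose that $\omega_*\mu^2$ reaches $\frac23$ at a first time $T$. Then $\ve T\ge\mu\ge\frac12$, so $\nu\ge\frac34$ and
\[
\frac{Th_T}h\ge\frac{\omega_*\mu^2\nu}{1-\omega_*\mu^2}=2\nu>1 .
\]
On the other hand, \eqref{cT} gives
\begin{equation}\label{mueq}
\frac{T\mu_T}\mu=1-\alpha\nu-(1+\alpha)\frac{Th_T}h .
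\end{equation}
So $\mu_T<0$ at that time, which is impossible. Since $R,u,h$ remain bounded on bounded intervals, with $R,h\ge1$, the solution is global.
\end{proof}

From now on, this solution and its associated quantities are written $R_*,u_*,h_*$, $c_*,\mu_*,\nu_*$, and $h_*'=\p_Th_*$.

\subsection{Complex parameters}
In order to obtain derivative bounds from Cauchy's estimates, we allow complex parameters. We also include a complex dilation $\zeta$ of time, and consider
\begin{equation}\label{odez}
R_T=\zeta u,\quad u_T=-\zeta\cG,\quad h_T=\zeta\cH,\qquad(R,u,h)|_{T=0}=(1,V,1).
\end{equation}
Here $T$ is replaced by $\zeta T$ in the definitions of $\mu$ and $\nu$, and powers are taken on the principal branch. The variable $T$ remains real, and $\tau=1+T$.

\begin{definition}
Let $V,\zeta,\omega\in\mathbb C$ and let $k,j:[0,\infty)\to\mathbb C$ be continuous. These parameters are \emph{$\eta$-admissible} if
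\[
|V-V_*|+|\zeta-1|\le\eta,\qquad|\omega-\omega_*|+\sup|k-\kappa_*|+\sup|j|\le\eta\kappa_* .
\]
For two sets of parameters, $\Delta$ denotes the difference of corresponding quantities, and
$\cE=|\Delta\omega|+\sup|\Delta k|+\sup|\Delta j|$.
\end{definition}

\begin{proposition}\label{lip}
There is a universal $\eta>0$ such that, for $\eta$-admissible parameters, the solution of \eqref{odez} exists for all $T\ge0$ and
\begin{gather}
\Big|\frac R{R_*}-1\Big|+\Big|\frac u{u_*}-1\Big|+\Big|\frac h{h_*}-1\Big|+\Big|\frac c{c_*}-1\Big|\le\frac1{100},\label{l1}\\
|\cG|\les\frac{c_*}\tau,\qquad|\cH|\les\frac{h_*}\tau,\qquad|u-V|\les\ve .\label{l2}
\end{gather}
For two $\eta$-admissible sets of parameters with the same $\zeta$,
\begin{equation}\label{l3}
|\Delta u-\Delta V|+|\Delta c|\les\ve|\Delta V|+\ve^{1/4}\La_*^{1/2}\cE\qquad\text{for all }T\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
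\textbf{Step 1. The right-hand sides.} For fixed $T$, we regard $\cG$ and $\cH$ as holomorphic functions of
\[
\mathbf z=\Big(\frac R{R_*}-1,\ \frac u{u_*}-1,\ \frac h{h_*}-1,\ \zeta-1,\ \frac{\omega-\omega_*}{\kappa_*},\ \frac{k-\kappa_*}{\kappa_*},\ \frac j{\kappa_*}\Big).
\]
On a polydisc about $\mathbf z=0$ of small universal radius $\eta_1$, the quantities $c,\mu,\nu$ differ from $c_*,\mu_*,\nu_*$ by factors $1+O(\eta_1)$, and $|\omega\mu^2|\le\frac34$ by \eqref{f2}. Hence \eqref{GH} and \eqref{f3} give
\begin{equation}\label{size}
|\cH|\les h_*',\qquad|\cG|\les\frac{c_*}{h_*}(c_*+\kappa_*)\les\frac{c_*}\tau .
\end{equation}
By Cauchy's estimates, the first and second $\mathbf z$-derivatives of $\zeta\cH$ and $\zeta\cG$ obey the same bounds on the polydisc of radius $\eta_1/2$. For the derivatives in the original variables $\omega,k,j$, direct differentiation of \eqref{GH} gives
\[
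|\p_{\omega,k,j}\cH|\les1,\qquad|\p_{\omega,k,j}\cG|\les\frac{c_*}{h_*}.
\]
At $\mathbf z=0$ we have $\p_h\cH\le0$, because $\kappa_*>0$ and because $c$ and $\mu$ are non-negative and non-increasing in $h$. On a polydisc of radius $\eta_2\le\eta_1/2$ we therefore have $\operatorname{Re}\p_h(\zeta\cH)\le C\eta_2h_*'/h_*$. By \eqref{f3}, we can fix a universal $\eta_2$ so that
\begin{equation}\label{sign}
\operatorname{Re}\p_h(\zeta\cH)\le\frac12\min\Big(\frac{h_*'}{h_*},\frac1\tau\Big).
\end{equation}

\textbf{Step 2. Differences.} Consider two solutions, on an interval $[0,T_1]$ on which both lie in the polydisc of radius $\eta_2$. Put $D(T)=|\Delta\zeta|+\sup_{[0,T]}|\Delta u|$. The first equation gives $|\Delta R|\les R_*D$. We integrate the derivatives of $\zeta\cH$ along the segment joining the two points of the polydisc. By Step 1, for almost every $T$,
\[
\p_T|\Delta h|\le\frac12\min\Big(\frac{h_*'}{h_*},\frac1\tau\Big)|\Delta h|+C(h_*'D+\cE).
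\]
As $D$ is non-decreasing, $2C(h_*D+\tau\cE)$ is a supersolution. Hence
\begin{equation}\label{dh}
|\Delta h|\les h_*D+\tau\cE .
\end{equation}
Using Step 1 again, we obtain
\[
|\p_T\Delta u|\les\frac{c_*}\tau D+\frac{c_*}{h_*}\cE,\qquad|\Delta c|\les c_*D+\frac{\tau c_*}{h_*}\cE .
\]
The last two bounds in \eqref{f2} imply $\tau c_*/h_*\les\ve^{1/4}\La_*^{1/2}\tau^{-b/2}$. Since also $c_*\les\ve\tau^{-2b}$, integration in $T$ gives
\begin{equation}\label{du}
|\Delta u-\Delta V|+|\Delta c|\les\ve D+\ve^{1/4}\La_*^{1/2}\cE .
\end{equation}
For small $\ve$ this yields
\begin{equation}\label{D}
D\les|\Delta V|+|\Delta\zeta|+\ve^{1/4}\La_*^{1/2}\cE .
\end{equation}

\textbf{Step 3. Continuation.} Let the second solution be that of Lemma \ref{frozen}. Then $\cE\le\eta\kappa_*$, so $D\les\eta$ by \eqref{D} and \eqref{kappa}. Since $\kappa_*\tau\les h_*$, \eqref{dh} gives $|\Delta h|\les\eta h_*$. If $\eta$ is small, the solution thus stays in a polydisc of radius $C\eta<\eta_2$. It is global and satisfies \eqref{l1}. Now \eqref{l2} follows from \eqref{size}, \eqref{f1} and \eqref{f3}, while \eqref{l3} follows from \eqref{du} and \eqref{D}.
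\end{proof}

\section{The approximate radial flow}\label{approx}

All fields are from now on regarded as functions of $(t,a)$. We write
\[
|f|_N=\sum_{|\beta|\le N}\ell^{|\beta|}|\p_a^\beta f| .
\]
The symbol $\nabla$ continues to denote the gradient in $x$.

\begin{proposition}\label{bg}
Let $m\ge1$ be an integer and let $\ve\le\ve_0(m)$. There is a smooth radial flow \eqref{radial} on $[0,\infty)\times\R^d$ with $(X,\bar v,\bar\sigma)=(a,U,\ve\alpha^{-1})$ at $t=0$, such that each $X(t,\cdot)$ is a diffeomorphism of $\R^d$. With $G=(\p_aX)^{-1}$, it satisfies
\begin{gather}
|\bar v|\les1,\qquad|\bar\sigma|_{N+1}\les\ve\tau^{-2b},\qquad\tau|G|_N\les\La^2,\label{b1}\\
\tau|\bar\sigma|_{N+1}|G|_N\les\min(1,\ve Q),\label{b2}\\
\tau\alpha\bar\sigma|Ga|\le\tfrac9{10}|a|,\label{b3}\\
|(t+\ell)\nabla\bar v-I|_N\les\theta,\label{b4}\\
(t+\ell)|\cR|_N\les\ve\tau^{-2b}\La^{-m/2}.\label{b5}
\end{gather}
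The implicit constants do not depend on $m$.
\end{proposition}

\begin{proof}
\textbf{Step 1. The iteration.} Let $(k^{(0)},j^{(0)})=(\kappa(y),0)$. Given $(k^{(i)},j^{(i)})$ as functions of $(T,y,\zeta)$, let $(R^{(i)},u^{(i)},h^{(i)})$ solve \eqref{odez} with the parameters $(V(y),\zeta,\omega(y),k^{(i)},j^{(i)})$. Following \eqref{hat}, set
\[
k^{(i+1)}=(1-\omega)u^{(i)}+\omega\p_yu^{(i)},\qquad j^{(i+1)}=\alpha^{-1}\p_yc^{(i)} .
\]

Fix $y_*\ge0$. For a small universal $0<\lambda\le\frac14$ and $0\le i\le m+1$, let
\[
B_i=\Big\{y\in\mathbb C:|y-y_*|<\Big(2-\frac i{m+1}\Big)\lambda\La_*\Big\}\subset\Gamma .
\]
On $B_0$ we have $\operatorname{Re}y\ge\frac12y_*-1$. By \eqref{A1} and Cauchy's estimate for $V''$,
\begin{equation}\label{slow}
|V'|\les\La_*^{-2},\qquad|1-\omega|+|\omega'|+|\kappa'|\les\La_*^{-3}\qquad\text{on }B_0,
\end{equation}
uniformly for small $\lambda$. We can thus fix $\lambda$ so that $(V(y),\zeta,\omega(y),\kappa(y),0)$ is $\frac\eta2$-admissible whenever $y\in B_0$ and $|\zeta-1|<\lambda$. Let
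\[
e_i=\sup|k^{(i+1)}-k^{(i)}|+\sup|j^{(i+1)}-j^{(i)}|,
\]
the suprema being taken over $T\ge0$, $y\in B_{i+1}$ and $|\zeta-1|<\lambda$. We claim that, for $0\le i\le m$, the $i$-th parameters are $\eta$-admissible on $B_i$ and
\begin{equation}\label{ei}
e_i\le\ve^{1/8}\La_*^{-2-i/2}.
\end{equation}

We argue by induction. Admissibility at step $i$ follows from \eqref{ei} at the earlier steps, provided $m\ve^{1/8}$ is small. The $i$-th solution is then global by Proposition \ref{lip}, and it is holomorphic in $(y,\zeta)$.

For $i=0$, we apply \eqref{l3} to the parameters at $y\in B_0$ and at $y_*$. Here $|\Delta V|\les\La_*^{-1}$ and $\cE\les\La_*^{-2}$. So, for fixed $(T,\zeta)$, the functions $u^{(0)}-V$ and $c^{(0)}$ oscillate by at most $C\ve^{1/4}\La_*^{-1}$ on $B_0$. Note that
\[
k^{(1)}-k^{(0)}=(1-\omega)(u^{(0)}-V)+\omega\p_y(u^{(0)}-V).
\]
Cauchy's estimate, \eqref{l2} and \eqref{slow} now give $e_0\les m\ve^{1/4}\La_*^{-2}$.

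For $i\ge1$, we apply \eqref{l3} to two consecutive iterates at the same $y\in B_i$. Since $\Delta V=\Delta\omega=0$,
\[
|u^{(i)}-u^{(i-1)}|+|c^{(i)}-c^{(i-1)}|\les\ve^{1/4}\La_*^{1/2}e_{i-1}.
\]
Cauchy's estimate and \eqref{slow} give $e_i\les m\ve^{1/4}\La_*^{-1/2}e_{i-1}$. This proves \eqref{ei} for $\ve\le\ve_0(m)$.

We let $(R,u,h,c)$ be the $m$-th iterate. The recursion does not involve $y_*$. By uniqueness for ordinary differential equations, at $\zeta=1$ we therefore obtain smooth real functions of $T\ge0$ and $y\ge0$, and these define the flow \eqref{radial}. For the same reason, each of these functions satisfies
\begin{equation}\label{dil}
f(T,y,\zeta)=f(\zeta T,y,1)\qquad\text{for real }\zeta .
\end{equation}

\textbf{Step 2. Bounds in the complex domain.} Let $|y-y_*|<\lambda$ and $|\zeta-1|<\lambda$. By \eqref{dil} and analytic continuation, \eqref{hdiff} remains valid if $T$ is replaced by $\zeta T$ and $\p_T$ by $\zeta^{-1}\p_T$. In this step we make these replacements in all formulas, keeping $\tau$, $h_*$, $c_*$ real. By \eqref{hdiff}, \eqref{ei} and $\La_*^{-2}\tau\les h_*$,
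\begin{equation}\label{hh}
|\tilde h-h|+\tau|\tilde h_T-h_T|+\tau|\hat\jmath-j|\les\ve^{1/8}\La_*^{-m/2}h_* .
\end{equation}
With \eqref{l1}, \eqref{l2} and Lemma \ref{frozen}, this gives
\begin{equation}\label{c1}
\begin{gathered}
\Big|\frac{\tilde h}{h_*}-1\Big|\le\frac1{50},\qquad\frac{\tau|c|}{|\tilde h|}\le\frac9{10},\qquad
\frac1{|R|}+\frac1{|\tilde h|}\les\frac1{h_*}\les\frac{\La_*^2}\tau,\\
\Big|\frac uR\Big|+\Big|\frac{\tilde h_T}{\tilde h}\Big|\les\frac1\tau .
\end{gathered}
\end{equation}
It also shows that the coefficients of $1/\ell$ and $a/\ell^2$ in \eqref{res2} are bounded by
\begin{equation}\label{c2}
C\La_*^{-m/2}c_*\tau^{-1}.
\end{equation}

Next put $Z=(1+T)u-R$. Then $|Z_T|=|(1+T)\cG|\les\tau^{-b}$, so $|Z|\les\tau^{1-b}$ on $B_m$. The radius of $B_m$ is at least $2\lambda$, whence $|Z_y|\les\tau^{1-b}$ for $|y-y_*|<\lambda$. From \eqref{ht} and \eqref{hdiff} we compute
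\[
(1+T)\tilde h_T-\tilde h=Z+\omega(Z_y-u)+\omega T(1+T)\cG .
\]
The right-hand side is $O(\tau^{1-b})$. Together with \eqref{c1}, this gives
\begin{equation}\label{c3}
\Big|\frac{(1+T)u}R-1\Big|+\Big|\frac{(1+T)\tilde h_T}{\tilde h}-1\Big|\les\min(1,\La_*^2\tau^{-b}).
\end{equation}

\textbf{Step 3. Derivatives at fixed time.} Fix $t$ and a label $a_*$. Let $y_*$ and $T_*$ be the corresponding values of $y$ and $T$. For any function $f$ estimated in Step 2, \eqref{dil} gives, for real $y$ near $y_*$,
\[
f(te^{-y},y,1)=f(T_*,y,e^{y_*-y}).
\]
The right-hand side is holomorphic in $|y-y_*|<\lambda/2$. Hence its derivatives at $y_*$ obey the same bound as $f$. As $|\p_a^\beta y|\les\ell^{-|\beta|}$ for $\beta\ne0$, so does $|f|_{N+1}$ at $(t,a_*)$.

A matrix with eigenvalue $f_1$ on $a^\perp$ and eigenvalue $f_2$ on $a$ equals
\[
f_1I+\frac{f_2-f_1}\omega\,\frac{a\otimes a}{\ell^2}.
\]
For $G$ and for $(t+\ell)\nabla\bar v-I$, the quotient is holomorphic, because $\tilde h-R$ is divisible by $\omega$. On at least one of the circles $|y-y_*|=\lambda/8$ and $|y-y_*|=3\lambda/8$ we have $|\omega|\ges1$. By the maximum principle, the quotient obeys the bounds of $f_1$ and $f_2$ in $|y-y_*|\le\lambda/8$.

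We conclude that $|G|_N\les h_*^{-1}$ and $|\bar\sigma|_{N+1}\les c_*$ at $(t,a_*)$. In view of \eqref{f1}, \eqref{f2} and \eqref{c1}, this proves \eqref{b1}--\eqref{b3}. Likewise \eqref{c3} gives \eqref{b4}, and \eqref{c2} gives \eqref{b5}. Finally $R>0$, and $|X|$ increases in $|a|$ with derivative $\tilde h\ge\frac12$. So $X(t,\cdot)$ is a diffeomorphism.
\end{proof}

\section{Weighted energy estimates}\label{energy}

\subsection{Equations for the perturbation}
We write $\sigma=\bar\sigma+\phi$, $v=\bar v+w$ and $\Psi=(\phi,w)$. In the coordinates $(t,a)$, with $\p_i=\p_{a_i}$, we have $\nabla=G\p_a$, and the material derivative is $\p_t+(Gw)^i\p_i$. Thus \eqref{sym} becomes
\begin{equation}\label{pert}
\p_t\Psi+\sA^i\p_i\Psi+\sB\Psi=\sF,\qquad\p_tK+(Gw)^i\p_iK=0,
\end{equation}
where
\begin{gather*}
\sA^i\xi_i=(Gw\cdot\xi)I+\alpha\sigma\begin{pmatrix}0&(G\xi)^{\top}\\KG\xi&0\end{pmatrix},\qquad
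\sB=\begin{pmatrix}\alpha\dv\bar v&(\nabla\bar\sigma)^{\top}\\\alpha K\nabla\bar\sigma&\nabla\bar v\end{pmatrix},\\
\sF=-\chi\cR-\big(0,\ \alpha(K-1)\bar\sigma\nabla\bar\sigma\big),
\end{gather*}
and $\chi=1$. With $\sM=\diag(1,K^{-1}I)$, the matrices $\sM\sA^i$ are symmetric. The eigenvalues of $\sA^i\xi_i$ are
\begin{equation}\label{eig}
Gw\cdot\xi,\qquad Gw\cdot\xi\pm\alpha\sigma\sqrt K\,|G\xi| .
\end{equation}

To justify all integrations by parts, in this section we allow any $\chi\in C_c^\infty(\R^d)$ with $|\chi|_N\les1$. We consider a smooth solution of \eqref{pert} on $[0,t_1]$, with $(\Psi,K-1)$ compactly supported and with data satisfying \eqref{data2}. Since $K$ is transported, $K\approx1$.

For a number $P\ge1$ to be chosen, define the weights
\[
W=\La^2\tau^b(1+Q)^P,\qquad W_1=\ell^\delta(1+\tau^{-b})
\]
and the energy densities
\[
\mathfrak e=\sum_{|\beta|\le N}\ell^{2|\beta|}\,\p^\beta\Psi\cdot\sM\p^\beta\Psi,\qquad
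\mathfrak e_1=\sum_{|\beta|\le N}\ell^{2|\beta|}|\p^\beta(K-1)|^2 .
\]
With $d\mathfrak m=\ell^{-d}da$, the energies are
\[
E(t)^2=\int W^2\mathfrak e\dm,\qquad E_1(t)^2=\int W_1^2\mathfrak e_1\dm .
\]

\begin{proposition}\label{en}
There are universal choices of $P$ and $m$ such that, if $\ve$ is smaller than a universal constant, then $E\les\ve$ and $E_1\les1$ on $[0,t_1]$.
\end{proposition}

The rest of this section proves Proposition \ref{en}. Until $P$ and $m$ are fixed, constants depending on them carry a subscript.

\subsection{Bootstrap assumption and preliminary estimates}
By \eqref{data2} we have $E(0)\le C_P\ve$ and $E_1(0)\les1$. We may therefore make the bootstrap assumption
\begin{equation}\label{BA}\tag{\bf BA}
E(t)\le\ve^{1/2}.
\end{equation}

Let $\Omega_0=\{|a|<2\}$ and $\Omega_l=\{2^l\le|a|<2^{l+1}\}$ for $l\ge1$. On each $\Omega_l$, at a fixed time, the functions $\ell,\La,\tau$ and $W_1$ vary by at most a universal factor, and $W$ by a factor $C_P$. In estimates on $\Omega_l$, they may thus be evaluated at any of its points. Put
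\[
\|f\|_l=\big\||f|_N\big\|_{L^2(\Omega_l,d\mathfrak m)} .
\]
After a dilation, this is equivalent to the $H^N$ norm on a fixed ball or annulus. Since $N>\frac d2+1$, the Sobolev and Moser inequalities (see \cite[Chapter 2]{Majda}) give, uniformly in $l$ and for $|\beta|\le N$,
\begin{equation}\label{moser}
\begin{gathered}
\sup_{\Omega_l}|f|_1\les\|f\|_l,\qquad\|fg\|_l\les\|f\|_l\|g\|_l,\\
\big\|\ell^{|\beta|}[\p^\beta,f]\p_ig\big\|_{L^2(\Omega_l,d\mathfrak m)}\les\|\ell^{-1}f\|_l\|g\|_l .
\end{gathered}
\end{equation}
As $W\ge\La^2\tau^b$, \eqref{BA} and \eqref{b1} imply
\begin{equation}\label{small}
\|\Psi\|_l\les\ve^{1/2}\La^{-2}\tau^{-b},\qquad\|\ell^{-1}G\|_l\,\|\Psi\|_l\les\frac{\ve^{1/2}\tau^{-b}}{t+\ell}.
\end{equation}

\begin{lemma}\label{entropy}
Under \eqref{BA}, $E_1$ is non-increasing. In particular $\|K-1\|_l\les\ell^{-\delta}$.
\end{lemma}

\begin{proof}
We have $(t+\ell)\p_t\log W_1\le-\frac b2\tau^{-b}$ and $\ell|\p_a\log W_1|\les1$. Apply $\p^\beta$ to the equation for $K$, multiply by $2W_1^2\ell^{2|\beta|-d}\p^\beta(K-1)$ and integrate by parts. The transport term and the commutator are estimated on each $\Omega_l$ by \eqref{moser} and \eqref{small}. Summing in $\beta$ and $l$, we obtain
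\[
\frac d{dt}E_1^2\le(-b+C\ve^{1/2})\int\frac{\tau^{-b}}{t+\ell}W_1^2\mathfrak e_1\dm\le0 .\qedhere
\]
\end{proof}

Let $\sD=\diag(d\alpha,I)$. We decompose
\[
\sA=\bar\sA+\sA',\qquad\sB=\frac{\sD}{t+\ell}+\bar\sB+\sB',
\]
where $\bar\sA$ and $(t+\ell)^{-1}\sD+\bar\sB$ are the values of $\sA$ and $\sB$ at $\Psi=0$, $K=1$. By \eqref{b2} and \eqref{b4}, we have the pointwise bound
\begin{equation}\label{bar}
|\ell^{-1}\bar\sA|_N+|\bar\sB|_N\les\frac\theta{t+\ell}.
\end{equation}
The entries of $\sA'$ and $\sB'$ are linear combinations of those of $Gw$, $\phi G$, $K\phi G$, $(K-1)\bar\sigma G$ and $(K-1)\nabla\bar\sigma$. Since $Q\ell^{-\delta}\les1$, \eqref{small}, \eqref{b2} and Lemma \ref{entropy} give
\begin{equation}\label{prime}
\|\ell^{-1}\sA'\|_l+\|\sB'\|_l\les\frac{\ve^{1/2}}{t+\ell}.
\end{equation}

\subsection{The energy inequality}

\begin{lemma}\label{ineq}
Under \eqref{BA}, there is a universal constant $C_1$, independent of $P$ and $m$, such that
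\begin{align*}
\frac d{dt}E^2\le{}&\int\Big(-2b+\Big(C_1-\frac{Pb}5\Big)\theta+C_P\ve^{1/2}\Big)\frac{W^2\mathfrak e}{t+\ell}\dm\\
&+C\int W^2\mathfrak e^{1/2}|\sF|_N\dm .
\end{align*}
\end{lemma}

\begin{proof}
Write $\Psi_\beta=\p^\beta\Psi$ and $\varpi=W^2\ell^{2|\beta|-d}$. Since $\sM\sA^i$ is symmetric,
\begin{align*}
\frac d{dt}\int\varpi\,\Psi_\beta\cdot\sM\Psi_\beta\,da={}&\int\Psi_\beta\cdot\big(\p_t(\varpi\sM)+\p_i(\varpi\sM\sA^i)\big)\Psi_\beta\,da\\
&+2\int\varpi\,\Psi_\beta\cdot\sM\big(\p^\beta\sF-\p^\beta(\sB\Psi)-[\p^\beta,\sA^i]\p_i\Psi\big)\,da .
\end{align*}
We sum over $|\beta|\le N$. The term with $\sF$ gives the last integral in the statement. For each of the other terms, we record an upper bound for the coefficient of $(t+\ell)^{-1}W^2\mathfrak e\dm$.

(i) \emph{The time derivative of $W$.} As $(t+\ell)\p_t\tau=\tau$, the coefficient is exactly $2b-2Pb\theta$.

(ii) \emph{The spatial derivative of $W$.} By \eqref{chain},
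\[
\p_a\log W=\frac a{\ell^2}\Big(\frac2\La-\frac{bT}\tau+P\theta\Big(\frac2\La+\frac{bT}\tau\Big)\Big).
\]
Let $s/(t+\ell)$ be the spectral radius of $\ell^{-2}a_i\sA^i$. This matrix is self-adjoint with respect to $\sM$, so the coefficient is at most
\[
2s\big(C+Pb\theta+2P\La^{-1}\big).
\]
By \eqref{eig} and the estimates which led to \eqref{prime}, we have $s\le\tau\alpha\bar\sigma|Ga|\ell^{-1}+C\ve^{1/2}$. Now \eqref{b3} and \eqref{b2} give
\[
s\le\tfrac9{10}+C\ve^{1/2},\qquad s\les\theta+\ve^{1/2},\qquad s\les\ve^{1/2}\La,
\]
where the last bound uses $\min(1,\ve\La^2)\le\ve^{1/2}\La$. The coefficient is therefore at most $\frac95Pb\theta+C\theta+C_P\ve^{1/2}$.

(iii) \emph{The derivatives of $\sM$, $\sA^i$ and $\ell^{2|\beta|-d}$.} We have $\ell|\p_a\sM|\les1$ by Lemma \ref{entropy}, and $\p_t\sM=-(Gw)^i\p_i\sM$. By \eqref{small}, \eqref{bar} and \eqref{prime}, the coefficient is at most $C(\theta+\ve^{1/2})$.

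(iv) \emph{The term $(t+\ell)^{-1}\sD$.} Since $\min(d\alpha,1)\ge2b$, it contributes $-4b$ when all derivatives fall on $\Psi$. For $\beta'\ne0$ we have $\ell^{|\beta'|}|\p^{\beta'}(t+\ell)^{-1}|\les\tau^{-1}(t+\ell)^{-1}$, and $\tau^{-1}\les\theta$. The other terms thus contribute $C\theta$.

(v) \emph{The terms $\p^\beta(\bar\sB\Psi)$ and $[\p^\beta,\bar\sA^i]\p_i\Psi$.} By Leibniz' rule and \eqref{bar}, they contribute $C\theta$. The estimate is pointwise, so its constant does not depend on $P$.

(vi) \emph{The terms $\p^\beta(\sB'\Psi)$ and $[\p^\beta,\sA'^{\,i}]\p_i\Psi$.} We apply \eqref{moser} and \eqref{prime} on each $\Omega_l$ and sum in $l$. They contribute $C_P\ve^{1/2}$.

Adding (i)--(vi) proves the lemma. The constant $C_1$ is independent of $m$ because the constants in Proposition \ref{bg} are.
\end{proof}

\begin{proof}[Proof of Proposition \ref{en}]
We fix $P\ge\max(1,5C_1/b)$ and then an integer $m\ge4P+6$. Both are now universal. We take $\ve\le\ve_0(m)$ so small that $C_P\ve^{1/2}\le b$. By Lemma \ref{ineq} and the Cauchy-Schwarz inequality,
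\[
E(t)^2\les\ve^2+\int_0^t\!\!\int(t'+\ell)W^2|\sF|_N^2\dm\,dt'.
\]
From \eqref{b1}, \eqref{b2}, \eqref{b5} and Lemma \ref{entropy},
\[
\|\sF\|_l\les\frac{\ve\tau^{-2b}}{t+\ell}\big(\La^{-m/2}+\ell^{-\delta}\big).
\]
Moreover $W\les\La^{2P+2}\tau^b$, and $\int_0^\infty\tau^{-2b}(t+\ell)^{-1}dt=(2b)^{-1}$. Since $\La\approx1+l$ and $\ell\approx2^l$ on $\Omega_l$, we conclude that
\[
E(t)^2\les\ve^2+\ve^2\sum_{l\ge0}(1+l)^{4P+4}\big((1+l)^{-m}+2^{-2\delta l}\big)\les\ve^2 .
\]
For small $\ve$ this improves \eqref{BA}, which therefore holds on all of $[0,t_1]$. The bound on $E_1$ follows from Lemma \ref{entropy}.
\end{proof}

\section{Global existence and the formation of rarefaction}\label{final}

\subsection{Construction of the solution}
We use the classical theory of symmetrizable hyperbolic systems with smooth coefficients, see Kato \cite{Kato} and \cite[Chapter 2]{Majda}. For $H^N$ data with $N>\frac d2+1$, there is a unique local solution which is continuous in $H^N$, and disturbances propagate with the characteristic speeds. The solution persists, together with any higher Sobolev regularity of the data, as long as its $C^1$ norm is bounded and its values stay in a compact subset of the region of hyperbolicity. For \eqref{pert} this region is $\{K>0\}$.

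\begin{proof}[Proof of Theorem \ref{main} (1)]
Let $\chi=\chi_1(a/L)$ with $L\ge1$, where $\chi_1\in C_c^\infty(\R^d;[0,1])$ equals $1$ near the origin. We multiply $(\phi_0,w_0,K_0-1)$ by $\chi$ and mollify on a sufficiently small scale. This preserves \eqref{data2}, uniformly in $L$. Where $\chi=0$, the state $\Psi=0$, $K=1$ solves \eqref{pert}, and its characteristic speeds are bounded by \eqref{b2}. The local solution is therefore smooth, and $(\Psi,K-1)$ has compact support on bounded time intervals. By Proposition \ref{en} and \eqref{moser}, it is global and satisfies
\begin{equation}\label{point}
|\Psi|_1\les\ve\La^{-2}\tau^{-b},\qquad|K-1|_1\les\ell^{-\delta},\qquad K\approx1 .
\end{equation}

As $L\to\infty$, these solutions are bounded in $H^N_{\rm loc}$ and their time derivatives in $H^{N-1}_{\rm loc}$, locally uniformly in $t$. By the Rellich and Arzel\`a-Ascoli theorems and the equations, a subsequence converges in $C^1_{\rm loc}([0,\infty)\times\R^d)$. The limit solves \eqref{pert} with $\chi=1$ and satisfies \eqref{point}. Returning to the variable $x$, we obtain a global $C^1$ solution of \eqref{sym} with the required data.

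Note that $c_s-\alpha\bar\sigma=\alpha\sqrt K\phi+\alpha(\sqrt K-1)\bar\sigma$. Hence \eqref{point}, \eqref{b1} and \eqref{b2} give
\begin{equation}\label{diff}
\tau|G|\big(|w|_1+|c_s-\alpha\bar\sigma|_1\big)\les\ve\tau^{-b}.
\end{equation}
For any $f$ we have $(t+\ell)|\nabla f|\les\tau|G||f|_1$. Using \eqref{b2}, \eqref{b4} and the symmetry of $\nabla\bar v$, we deduce
\begin{equation}\label{grad}
|(t+\ell)\nabla v-I|+(t+\ell)|\nabla c_s|\les\theta,\qquad(t+\ell)|\curl v|\les\ve\tau^{-b}.
\end{equation}
Also $|v|\les1$ and $|\sigma|\les\ve$. The particle paths are thus global, and along them $\sigma=\sigma(0)\exp(-\alpha\int\dv v\,dt)>0$. So we have a solution of \eqref{euler} with $\rho>0$. Undoing the scaling gives the stated bounds.

The characteristic speeds of this solution are bounded. Uniqueness among $C^1$ solutions, continuity in $H^N_{\rm loc}$ and higher regularity therefore follow from the local theory in backward cones.
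\end{proof}

The remaining assertions are invariant under the scaling, so we continue to use the rescaled variables.

\subsection{Rarefaction along sound rays}

\begin{proof}[Proof of Theorem \ref{main} (2)]
Let $x(t)=X(t,a(t))$ be any curve with $|\dot x-v|\le c_s$. Then $\dot a=G(w+\dot x-v)$, and so
\[
(t+\ell)|\dot y|\le\tau\ell^{-1}|Ga|(|w|+c_s)\le\min\big(\tfrac{19}{20},CQ\big)
\]
by \eqref{b2}, \eqref{b3} and \eqref{diff}. In the rest of this proof, constants may depend on the curve. The first bound gives $\ell=O(t^{19/20})$ as $t\to\infty$. Hence $\tau^{-1}=O(t^{-1/20})$ and $Q=O(t^{-b/40})$. By the second bound, $\dot y$ is then integrable. So $\ell$ stays bounded and $\theta=O(t^{-b})$. The first assertion now follows from \eqref{grad}.

By the continuity equation and \eqref{ray}, we obtain
\[
\frac{d}{dt}\log(t^d\rho)=O(t^{-1-b}),\qquad\frac d{dt}\log(t|\xi|)=O(t^{-1-b})
\]
along particle paths and sound rays respectively. Both right-hand sides are integrable at infinity.
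\end{proof}

\subsection{Persistence of the compression wave}

\begin{proof}[Proof of Theorem \ref{main} (3)]
The hypothesis means $n\alpha<1$. Define $\mu_1>0$ by
\[
\mu_1^2=\frac{1-n\alpha}{12n(1+\alpha)}.
\]
For the solution of Lemma \ref{frozen} we have $Th_*'/h_*\le3(\kappa_*T+n\mu_*^2)$. By \eqref{mueq},
\[
\frac{T\p_T\mu_*}{\mu_*}\ge\frac{1-n\alpha}2\qquad\text{whenever }0<\mu_*\le\mu_1\text{ and }\kappa_*T\le n\mu_1^2 .
\]
Let $T_2\ge\max(1,T_0)$, and let $y_*$ be so large that $\kappa_*T_2\le n\mu_1^2$. If $\mu_*(T_2)<\mu_1$, then $\mu_*<\mu_1$ on $[1,T_2]$. Since $\mu_*(1)\approx\ve$, it would follow that $\mu_*(T_2)\ges\ve T_2^{(1-n\alpha)/2}$. We fix $T_2=T_2(\ve)$ so large that this is impossible. Thus $\mu_*(T_2)\ge\mu_1$ and $\nu_*(T_2)\ge\frac34$ for all large $y_*$.

For large $t$, consider the material sphere on which $T=T_2$, that is, $y=y_*=\log(t/T_2)$. By \eqref{l1} and \eqref{f2}, the radial flow satisfies $\nu\mu\ge\frac23\mu_1$ and $\mu\le\frac9{10}$ there. As $t\to\infty$ we have $\omega\to1$. Moreover $k,j,\hat k,\hat\jmath$ and $\tilde h-h$ tend to zero, by \eqref{kappa}, \eqref{ei} and \eqref{hdiff}. Hence \eqref{GH}, \eqref{hdiff} and \eqref{cT} give
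\[
t\,\p_r\bar v_r=\frac{T\tilde h_T}{\tilde h}=\frac{\nu\mu^2}{1-\mu^2}+o(1)
\]
and
\[
t\,\p_r\bar\sigma=\sqrt\omega\,\frac T{\tilde h}(\hat\jmath+\nu c+\mu\cH)=\frac{\nu\mu}{1-\mu^2}+o(1).
\]
Consequently
\[
t\,\p_r\bar\sigma\ge\frac23\mu_1+o(1),\qquad t\,\p_r(\bar v_r-\bar\sigma)=-\frac{\nu\mu}{1+\mu}+o(1)\le-\frac13\mu_1+o(1).
\]
By \eqref{diff}, replacing $(\bar v,\bar\sigma)$ with $(v,\alpha^{-1}c_s)$ changes these quantities by at most $C\ve$. The assertion follows with $\mu_0=\mu_1/4$. This completes the proof of Theorem \ref{main}.
\end{proof}

\end{document}
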